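\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{a4wide}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\title{Failure of unique continuation for $n$-harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\S{{\mathbb S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
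\newcommand{\vol}{\mathrm{vol}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
For any $n\geq 7$ and any $p\in(1,\infty)$ with $p\neq2$, we construct a smooth metric on $\S^n$ and a nontrivial smooth $p$-harmonic map into the round sphere $\S^4$ which is constant on an open set. In particular, $n$-harmonic maps do not have the unique continuation property. The property also fails for $p$-energy minimizers with values in $\R^4$, for metrics arbitrarily $C^\infty$-close to the Euclidean one.
\end{abstract}

\maketitle
\sloppy

\section{Introduction}
This paper concerns unique continuation for $p$-harmonic maps from a Riemannian manifold $(M^n,g)$ into a submanifold $\cN$ of Euclidean space. They are the critical points of
\[
 \mathcal{E}_p(u)\coloneqq\int_M|\nabla u|_g^p\,d\vol_g,\qquad u\colon M\to\cN,
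\]
and they are characterized by
\begin{equation}\label{eq:pharm}
 \div_g\big(|\nabla u|_g^{p-2}\nabla u\big)\perp T_u\cN .
\end{equation}
If $p=2$ and $M$ is connected, a smooth solution which is constant on an open set is constant, for all smooth metrics and targets. This is Sampson's theorem \cite{Sampson}, which rests on the work of Aronszajn \cite{Aronszajn}. Whether the same holds for $p\neq2$ is a long-standing question. We show that it holds for no other exponent.

\begin{theorem}\label{th:main}
Let $n\geq7$ and $p\in(1,\infty)\setminus\{2\}$, for instance $p=n$. There exist a $C^\infty$ metric $g$ on $\S^n$ and a surjective $C^\infty$ $p$-harmonic map from $(\S^n,g)$ onto the round sphere $\S^4$ which is constant on a nonempty open set.
\end{theorem}

The proof gives more. On any Riemannian $n$-manifold one can change the metric inside a given ball so that there is such a map which is constant outside the ball. Moreover, the phenomenon is caused neither by the curvature of the target nor by a lack of minimality.

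\begin{theorem}\label{th:flat}
Let $n\geq7$ and $p\in(1,\infty)\setminus\{2\}$. In every $C^\infty$-neighborhood of the Euclidean metric on the closed unit ball $\overline{B^n}$ there is a metric $g$ for which the system
\[
 \div_g\big(|\nabla u|_g^{p-2}\nabla u\big)=0
\]
has a solution $u\in C^\infty(\overline{B^n},\R^4)$ whose zero set is exactly the half-ball $\{x_1\geq0\}$.
\end{theorem}

By convexity, this map minimizes $\mathcal{E}_p$ for its boundary values. Hence the $p$-Laplace system with smooth coefficients admits no doubling inequality or frequency bound of the kind proved for linear equations by Garofalo and Lin \cite{GL}.

Our motivation comes from the conformally invariant case $p=n$. Martino, Mazowiecka and Schikorra \cite{MMS} recently extended the existence theorem of Sacks and Uhlenbeck \cite{SU} to all dimensions: a closed manifold with $\pi_{n+k}(\cN)\neq\{0\}$ for some $k\geq 0$ contains a nontrivial $n$-harmonic sphere. For $n=2$ a nontrivial harmonic sphere is a branched immersion, whatever the metric on $\S^2$. For $n\geq3$ the first question about the shape of such a map is whether the set $\{\nabla u=0\}$, where \eqref{eq:pharm} degenerates, can have interior points. Theorem~\ref{th:main} shows that it can, for a suitable conformal structure on $\S^n$, $n\geq7$.

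Few positive results are known for $p\neq2$. Unique continuation holds for scalar $p$-harmonic functions in the plane \cite{Alessandrini,BI,Manfredi}. For conditional results in higher dimensions and an account of the problem see Granlund--Marola \cite{GM}, and for weakly conformal maps see the recent work of Iliashenko \cite{Iliashenko}. The counterexamples known to us have rough coefficients. These are the linear examples of Pli\'s \cite{Plis} and Miller \cite{Miller} and the quasilinear examples of Martio \cite{Martio}. Our theorems do not settle the scalar equation, the exactly Euclidean or round metric, or the dimensions $n\leq6$.

The outer scheme of the proof goes back to Pli\'s and Miller. A solution decaying in a variable $t$ is passed through plane waves of higher and higher frequency, so that it reaches zero at a finite value of $t$. In the linear examples the frequency is raised by the roughness of the coefficients. Here the nonlinearity has to do this work.

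There is an evident obstacle: when two plane waves compete, the one with the lower frequency decays more slowly and takes over. We get around it with waves carrying two small periodic modulations, of squared amplitudes $E=(E_1,E_2)$. Let $K$ measure the frequency of a wave and $Y\in\R^2$ its direction. The modulations settle at $LE=Y$ for a certain matrix $L$, and a wave can be replaced by a nearby one whenever
\[
 dK<E\cdot dY=E\cdot L\,dE .
\]
The main observation is that \emph{for $p\neq2$ the matrix $L$ is not symmetric}. The form $E\cdot L\,dE$ is therefore not closed, and a loop in the $E$-plane raises the frequency. This gives a solution up to errors vanishing to infinite order. The metric is used only to absorb these errors.

{\bf Outline.} In Section~\ref{s:prelim} we reduce the equation for a pair of modulated waves to a system of ordinary differential equations. This is the method of amplitude equations from pattern formation, see \cite{CH}, carried out to all orders. In Section~\ref{s:reduced} we compute the leading terms of that system. Section~\ref{s:transfer} contains the loop which raises the frequency. In Section~\ref{s:main} we iterate the loop and construct the metric.

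{\bf Notation.} We fix $p\in(1,\infty)\setminus\{2\}$ and write $\T=\R/2\pi\Z$. Unless a metric is indicated, $\nabla$, $\div$ and $\Delta$ are the flat operators in all the variables $(t,x)\in\R\times\R^3$. The dot product of complex vectors is bilinear. We write $O(\eps^\infty)$ for a quantity which, together with each of its derivatives, is $O(\eps^N)$ for every $N$. Similarly, $O(\eps^\infty)|\psi|$ denotes a quantity each of whose derivatives, of order zero or higher, is $O(\eps^N|\psi|)$ for every $N$.

\section{Preliminaries: Modulated plane waves}\label{s:prelim}
For $m\in[0,3]$ and a map $\psi(t,x)$ with values in $\C^2$ and $\nabla\psi\neq0$ we set
\begin{equation}\label{eq:R}
 \cR_m(\psi)\coloneqq\Delta\psi+\nabla\beta\cdot\nabla\psi-m\psi,\qquad
 \beta\coloneqq\tfrac{p-2}{2}\log\big(|\nabla\psi|^2+m|\psi|^2\big).
\end{equation}
Thus $\cR_0(\psi)=0$ is the $p$-Laplace system. The parameter $m$ will account for a factor $\S^3$ in the domain.

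Let $\eta>0$ be small. It will be fixed in Lemma~\ref{la:reduced}. For $r=1,2$ we define
\begin{gather*}
 \mu=(p\eta)^{-1/2},\qquad \Lambda=(p-1)\mu^2,\qquad q_1=1,\quad q_2=2,\qquad \theta_r=q_rx_r,\\
 c(Q)=\big(2p-(p-2)\eta Q\big)^{-1/2},\qquad \xi_r=q_r\,c(q_r^2),\qquad b_r=-\frac{q_r}{2\xi_r},\\
 \phi_r=\cos\theta_r+ib_r\sin\theta_r .
\end{gather*}
Then $\mu^2+\Lambda=1/\eta$, $\Lambda>|\xi|^2$, and $b_r=b+O(\eta)$ with $b\coloneqq-\sqrt{p/2}$.

Let $x'=(x_1,x_2)$ and $\Gamma=q_1\Z\times q_2\Z$. We denote by $\cT$ the algebra of finite sums $\sum_{\kappa\in\Gamma}a_\kappa e^{i\kappa\cdot x'}$ with \emph{real} coefficients. It is the sum of the constants and the planes
\[
 \cT_\kappa=\cT_{-\kappa}=\{\sa\cos(\kappa\cdot x')+i\sbb\sin(\kappa\cdot x')\colon \sa,\sbb\in\R\},\qquad\kappa\in\Gamma\setminus\{0\}.
\]
If $\sa\cos\theta_r+i\sbb\sin\theta_r$ is the component of $F\in\cT$ in the plane containing $\phi_r$, we put
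\[
 \Pi_rF\coloneqq\sa+\tfrac{2b_r}{p}\,\sbb .
\]
With $\partial_\xi=\xi_1\partial_1+\xi_2\partial_2$, the following operators arise when \eqref{eq:R} is linearized at a plane wave:
\begin{gather*}
 \cB\Phi=(p-2)(\Re\Phi+\eta\,\partial_\xi\Im\Phi),\qquad
 \cL_0=\Delta+2i\partial_\xi,\qquad \cL=\cL_0+i\partial_\xi\cB,\\
 \cM\Phi=p\Phi+\cB\Phi+i(p-2)\eta\,\partial_\xi\Re\Phi .
\end{gather*}

\begin{lemma}\label{la:linear}
For all small $\eta>0$ outside a countable set, $\cL_0$ is invertible on every $\cT_\kappa$, and $\cL$ is invertible on every $\cT_\kappa$ except the two planes containing $\phi_1$ and $\phi_2$. On the plane containing $\phi_r$ the kernel of $\cL$ is $\R\phi_r$ and its range is the kernel of $\Pi_r$. Moreover,
\begin{equation}\label{eq:PiM}
 \Pi_r\cM\phi_r=3p-2+O(\eta)>0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\kappa=(l_1q_1,l_2q_2)\neq0$, $Q=|\kappa|^2$ and $s=\kappa\cdot\xi=l_1c(1)+4l_2c(4)$. The eigenvalues of $\cL_0$ on $\cT_\kappa$ are $-Q\mp2s$. In the coordinates $(\sa,\sbb)$, the matrix of $\cL$ and its determinant are
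\begin{equation}\label{eq:matrix}
 -\begin{pmatrix}Q&2s\\ ps&Q+(p-2)\eta s^2\end{pmatrix},\qquad
 D=Q^2-s^2\big(2p-(p-2)\eta Q\big).
\end{equation}
The functions $Q\pm2s$ and $D$ are analytic in $\eta$ on an interval around $0$ which does not depend on $\kappa$. So it suffices to find out when they vanish identically.

Since $p\neq2$, the germs $\eta\mapsto c(Q')$ for distinct $Q'\geq0$ are linearly independent: their Taylor coefficients form a Vandermonde matrix up to nonzero factors. As $c(0)$ is constant, $Q\pm2s\not\equiv0$. If $D\equiv0$, then $l_1c(1)+4l_2c(4)\equiv\pm Qc(Q)$, which forces $(l_1,l_2)=(\pm1,0)$ or $(0,\pm1)$. In these cases $D=0$ and $Q+2sb_r=0$, which gives the kernel and the range. Finally, $\Pi_r\cM\phi_r=2p-2+2b^2+O(\eta)$.
\end{proof}

From now on $\eta$ is as in Lemma~\ref{la:linear}, and $\eps>0$ is a second small parameter. The \emph{label} of a wave vector $\zeta\in\R^3$ is the pair $(X,K)\in\R^2\times\R$ given by
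\begin{equation}\label{eq:label}
 (\zeta_1,\zeta_2)=\xi+\eps^2X,\qquad |\zeta|^2+m=\Lambda+\eps^4K .
\end{equation}
Take two wave vectors $\zeta^\pm$ with labels $(X^\pm,K^\pm)$, and denote the right-hand sides of \eqref{eq:label} by $\xi^\pm$ and $\Lambda^\pm$. We regard vectors of $\R^2$ as pointing in the $x'$-directions. For a map $\psi=(\psi^-,\psi^+)$ of the form
\begin{equation}\label{eq:ansatz}
 \psi^\pm=\exp\big(i\zeta^\pm\cdot x+S^\pm(t,x')\big)
\end{equation}
we have $\cR_m(\psi)=(R^-\psi^-,R^+\psi^+)$, where
\begin{equation}\label{eq:Rpm}
\begin{split}
 R^\pm&=\Delta S^\pm+\nabla(S^\pm+\beta)\cdot\nabla S^\pm+i\xi^\pm\cdot\nabla(2S^\pm+\beta)-\Lambda^\pm,\\
 \beta&=\tfrac{p-2}{2}\log\sum_\pm e^{2\Re S^\pm}\big(|\nabla S^\pm|^2+2\xi^\pm\cdot\nabla\Im S^\pm+\Lambda^\pm\big).
\end{split}
\end{equation}
We will take $S^\pm=\alpha^\pm(t)+\Phi^\pm$ with $\alpha^\pm$ real and $\Phi^\pm$ small. The share of $\psi^+$ is measured by
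\[
 I\coloneqq\frac{e^{2\alpha^+}}{e^{2\alpha^-}+e^{2\alpha^+}} .
\]
We allow $\alpha^+\equiv-\infty$, that is, $\psi^+\equiv0$ and $I\equiv0$. For any pair $F^\pm$ we write
\[
 \bar F\coloneqq(1-I)F^-+IF^+,\qquad [F]\coloneqq F^--F^+ .
\]

\begin{lemma}\label{la:formal}
There exist smooth real functions $\lambda^\pm,f_1,f_2$ of $\eps$, $I$, $z\in\R^2$ and the two labels, and smooth complex functions $\Phi^\pm$ of the same variables and of $x'\in\T^2$, with
\[
 \Phi^\pm=\eps(z_1\phi_1+z_2\phi_2)+O(\eps^2),\qquad\lambda^\pm=\mu+O(\eps^2),\qquad f_r=0\ \text{ if }z_r=0,
\]
such that the following holds, uniformly for $z$ and the labels in bounded sets.
\begin{enumerate}
\item[(a)] If $\alpha^\pm(t)$ and $z(t)$ solve
\begin{equation}\label{eq:ode}
 \dot\alpha^\pm=-\lambda^\pm,\qquad\dot z=f,
\end{equation}
then the map \eqref{eq:ansatz} with $S^\pm=\alpha^\pm+\Phi^\pm$ satisfies $\cR_m(\psi)=O(\eps^\infty)|\psi|$.
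\item[(b)] Up to $O(\eps^\infty)$, the restriction of $(\Phi^-,\lambda^-,f)$ to $I=0$ does not depend on $(X^+,K^+)$, and the restriction of $(\Phi^+,\lambda^+,f)$ to $I=1$ is the same function, evaluated at $(X^+,K^+)$ in place of $(X^-,K^-)$. At $z=0$ these restrictions equal $\big(0,\sqrt{\Lambda^\mp/(p-1)},0\big)$, respectively.
\end{enumerate}
\end{lemma}
\begin{proof}
Along a solution of \eqref{eq:ode}, the derivative $\partial_t$ acts on functions of $(I,z)$ as the vector field
\begin{equation}\label{eq:field}
 2I(1-I)[\lambda]\,\partial_I+f_1\partial_{z_1}+f_2\partial_{z_2}.
\end{equation}
Furthermore, $\beta$ is the sum of a function of $(x',I,z)$ and of $\frac{p-2}{2}\log(e^{2\alpha^-}+e^{2\alpha^+})$, whose derivative is $-(p-2)\bar\lambda$. Thus $R^\pm$ are functions of $\eps$, $x'$, $I$, $z$ and the labels. We first solve $R^\pm=0$ in formal series
\[
 \Phi^\pm=\eps\Phi_1+\sum_{l\geq2}\eps^l\Phi_l^\pm,\qquad
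 \lambda^\pm=\mu+\sum_{l\geq2}\eps^l\lambda_l^\pm,\qquad
 f_r=\sum_{l\geq1}\eps^lf_{r,l},
\]
where $\Phi_1=z_1\phi_1+z_2\phi_2$. The coefficients are polynomials in $I$, $z$ and the labels. We require that $\Phi^\pm_l\in\cT$ has mean zero and that $\bar\Phi_l$ contains no term $\cos\theta_r$ for $l\geq2$.

At order $\eps^0$ the equation is $(p-1)\mu^2=\Lambda$, and at order $\eps$ it is $\cL\Phi_1=0$. Both hold. At order $\eps^l$, $l\geq2$, it reads
\[
 \cL_0\Phi_l^\pm+i\partial_\xi\cB\bar\Phi_l+\mu\big(p\lambda_l^\pm+(p-2)\bar\lambda_l\big)-\mu\sum_rf_{r,l-1}\cM\phi_r=F_l^\pm .
\]
Here $F_l^\pm$ involves only $\Phi^\pm_{l'}$, $\lambda^\pm_{l'}$ and $f_{r,l'-1}$ with $l'<l$, because \eqref{eq:field} raises the order in $\eps$. It is a polynomial with values in $\cT$, because $\cT$ is closed under products, complex conjugation and $i\partial_r$. Taking the difference and the average, we obtain the equivalent system
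\begin{equation}\label{eq:recursion}
\begin{split}
 \cL_0[\Phi_l]+p\mu[\lambda_l]&=[F_l],\\
 \cL\bar\Phi_l+2(p-1)\mu\bar\lambda_l-\mu\sum_rf_{r,l-1}\cM\phi_r&=\bar F_l .
\end{split}
\end{equation}
By Lemma~\ref{la:linear} it has exactly one normalized solution. Only finitely many Fourier modes occur at each order.

The problem is invariant under $(\theta_r,z_r)\mapsto(\theta_r+\pi,-z_r)$. By uniqueness, $f_r$ is odd in $z_r$ and even in the other component of $z$. The field \eqref{eq:field} is tangent to $\{I=0\}$, and there the second equation of \eqref{eq:recursion} involves only objects with the sign $-$. On $\{I=1\}$ it is the same equation for the objects with the sign $+$. On $\{z=0\}$, induction shows that $F_l^\pm$ is independent of $x'$, so $\Phi^\pm_l=0$. If also $I=0$, then \eqref{eq:field} vanishes and the equation $R^-=0$ becomes $(p-1)(\lambda^-)^2=\Lambda^-$. This proves (b) for the formal series.

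By Borel's lemma, the series for $\Phi^\pm$, $\lambda^\pm$ and $f_r/z_r$ are the Taylor series at $\eps=0$ of smooth functions. For these functions $R^\pm$ is smooth and vanishes to infinite order at $\eps=0$. This gives (a).
\end{proof}

\section{The reduced equations}\label{s:reduced}
We put $E_r\coloneqq z_r^2$ and $Y_r\coloneqq2|b_r|^3q_rX_r$, and from now on we write labels as $(Y,K)$.

\begin{lemma}\label{la:reduced}
One can fix $\eta$ so that the solutions of \eqref{eq:ode} satisfy
\begin{align}
 \dot I&=\tfrac{2}{p\mu}\,\eps^4\,I(1-I)\Big(K^--K^++E\cdot(Y^+-Y^-)+O(\eps)\Big),\label{eq:I}\\
 \dot E_r&=\tau_r\,\eps^2\,E_r\Big(\bar Y_r-(LE)_r+O(\eps)\Big),\label{eq:E}
\end{align}
uniformly for $E$ and the labels in bounded sets. Here $\tau_r>0$, and $L$ is a constant real $2\times2$ matrix with
\begin{equation}\label{eq:L}
 (p-2)L_{rr}>0,\qquad|L_{12}|\leq\tfrac1{10}|L_{11}|,\qquad|L_{21}|\leq\tfrac1{10}|L_{22}|,\qquad L_{12}\neq L_{21}.
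\end{equation}
\end{lemma}
\begin{proof}
The term $F_2^\pm$ in \eqref{eq:recursion} is quadratic in $\Phi_1$, is the same for both signs, and has no component in the planes of $\phi_1,\phi_2$. Hence $f_{r,1}=0$, $[\lambda_2]=0$, and
\[
 \Phi_2^\pm=\Phi_2=z_1^2\Phi_{11}(x_1)+z_2^2\Phi_{22}(x_2)+z_1z_2\Phi_{12}(x').
\]
In particular, the field \eqref{eq:field} is $O(\eps^2)$.

\textsc{Step 1:} \underline{The equation for $I$}. Subtracting the two equations $R^\pm=0$ gives
\[
 \Delta[S]+\nabla(S^-+S^++\beta)\cdot\big(\nabla[S]+i\eps^2[X]\big)+i(\xi^-+\xi^+)\cdot\nabla[S]=\eps^4[K].
\]
Let
\[
 U\coloneqq2\Phi_1+\cB\Phi_1=\sum_rz_r\big(2b_r^2\cos\theta_r+2ib_r\sin\theta_r\big)=\sum_{r,\pm}z_rb_r(b_r\pm1)e^{\pm i\theta_r}.
\]
At order $\eps^3$ we find $\cL_0[\Phi_3]+p\mu[\lambda_3]+i[X]\cdot\nabla U=0$. Since $\cL_0e^{\pm i\theta_r}=-q_r^2(1\mp1/b_r)e^{\pm i\theta_r}$, it follows that $[\lambda_3]=0$ and
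\[
 [\Phi_3]=\sum_{r,\pm}\mp\frac{[X_r]\,z_rb_r^2\,(b_r\pm1)}{q_r(b_r\mp1)}\,e^{\pm i\theta_r}.
\]
The mean value of $\nabla U\cdot\nabla[\Phi_3]$ over $\T^2$ is therefore $-2\sum_rb_r^3q_r[X_r]z_r^2=E\cdot[Y]$. Taking the mean value at order $\eps^4$ we get
\[
 p\mu[\lambda_4]+E\cdot[Y]=[K].
\]
As $\dot I=2I(1-I)[\lambda]$, this proves \eqref{eq:I}.

\textsc{Step 2:} \underline{The equation for $E$}. For $\Phi=A+iB\in\cT$ and a constant $\lambda$, the one-component version of \eqref{eq:Rpm} with $S=-\lambda t+\Phi$ and label $0$ is
\begin{equation}\label{eq:P}
\begin{gathered}
 \cP(\Phi)=\cL_0\Phi+\nabla(\Phi+\beta)\cdot\nabla\Phi+i\partial_\xi\beta+(p-1)(\lambda^2-\mu^2),\\
 \beta=(p-2)\big(A+\tfrac12\log(1+\eta G)\big),\qquad G=2\partial_\xi B+|\nabla\Phi|^2+\lambda^2-\mu^2 .
\end{gathered}
\end{equation}
With $\lambda=\mu+\eps^2\bar\lambda_2$ we have $\cP(\eps\Phi_1+\eps^2\Phi_2)=\eps^3P_3+O(\eps^4)$, where $P_3$ is cubic in $z$. The mean value of this identity at order $\eps^2$ shows that $\mu\bar\lambda_2$ stays bounded as $\eta\to0$. The averaged equation at order $\eps^3$ is
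\begin{multline*}
 \cL\bar\Phi_3+2(p-1)\mu\bar\lambda_3-\mu\sum_rf_{r,2}\cM\phi_r\\
 +i\bar X\cdot\nabla U+i(p-2)\eta\,\partial_\xi(\bar X\cdot\nabla\Im\Phi_1)+P_3=0 .
\end{multline*}
We apply $\Pi_r$. We have $\Pi_r(i\bar X\cdot\nabla U)=(b_r^{-2}+2/p)\bar Y_rz_r$, and by parity $\Pi_rP_3=z_r(\ell_{r1}E_1+\ell_{r2}E_2)$ for some constants $\ell_{rr'}$. By \eqref{eq:PiM},
\[
 \mu\big(3p-2+O(\eta)\big)f_{r,2}=z_r\Big(\big(\tfrac4p+O(\eta)\big)\bar Y_r+\ell_{r1}E_1+\ell_{r2}E_2\Big),
\]
where the terms $O(\eta)$ are constants. This is \eqref{eq:E}, with
\begin{equation}\label{eq:Lell}
 L_{rr'}=-\big(\tfrac p4+O(\eta)\big)\ell_{rr'} .
\end{equation}
It remains to compute $\ell_{rr'}$. At $\eta=0$ the nonlinear part of $\cP$ is the quadratic expression
\[
 \cQ(\Phi)=(p-1)|\nabla A|^2-|\nabla B|^2+ip\,\nabla A\cdot\nabla B .
\]

\textsc{Step 3:} \underline{The diagonal entries}. On the plane of $\cos2\theta_r$ the determinant in \eqref{eq:matrix} is $12q_r^4+O(\eta)$. So, up to an error $O(\eta)$, we may compute at $\eta=0$. Dropping the index $r$ from $q$ and $\theta$, we have
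\[
 \cQ(\phi_r)=\text{const}-q^2\big(\tfrac{3p-2}{4}\cos2\theta+\tfrac{ipb}{2}\sin2\theta\big).
\]
Hence $\Phi_{rr}=\sa\cos2\theta+ib\,\scc\sin2\theta$, where
\[
 -4\sa+2\scc=\tfrac{3p-2}{4},\qquad2\sa-4\scc=\tfrac p2,\qquad\text{so that}\quad\sa=-\tfrac{2p-1}{6}.
\]
The component of $\cQ(\phi_r+\Phi_{rr})$ in the plane of $\phi_r$ is
\[
 q^2\big(2(p-1)\sa-p\scc\big)\cos\theta+iq^2pb\,(\scc-\sa)\sin\theta .
\]
Applying $\Pi_r$ gives $q^2(p-2)\sa$. Therefore
\begin{equation}\label{eq:diag}
 \ell_{rr}=-\tfrac16(p-2)(2p-1)q_r^2+O(\eta).
\end{equation}

\textsc{Step 4:} \underline{The off-diagonal entries}. Suppose that $\log(1+\eta G)$ in \eqref{eq:P} is replaced by $\eta G$. Then the variables separate: if $\Phi'$ depends only on $x_1$ and $\Phi''$ only on $x_2$, then $\cP(\Phi'+\Phi'')=\cP(\Phi')+\cP(\Phi'')$ up to a constant, and $\lambda$ affects only the constant term. This has two consequences for the true operator. First, $\Phi_{12}$ is forced only by the term $-\frac12\eta^2G^2$ of the logarithm. Second, the terms of $\ell_{12}$ and $\ell_{21}$ which do not contain $\Phi_{12}$ are $O(\eta^2)$.

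Since $G=-\eps(z_1\cos\theta_1+4z_2\cos\theta_2)+O(\eps^2)$, the quadratic term of the logarithm contributes
\[
 -(p-2)\eta^2\big(\cos(\theta_1+\theta_2)+\cos(\theta_1-\theta_2)\big)
\]
to the coefficient of $\eps^2z_1z_2$ in $\beta$. Hence
\[
 \cL\Phi_{12}+i(p-2)\eta^2\sum_{\kappa=(1,\pm2)}(\kappa\cdot\xi)\sin(\kappa\cdot x')=0 .
\]
By \eqref{eq:matrix} with $Q=5$, the component of $\Phi_{12}$ in each of these two planes is given by
\[
 \sa=-\frac{2(p-2)\eta^2s^2}{D},\qquad\sbb=-\frac{5}{2s}\,\sa .
\]
For $\kappa=(1,-2)$ we have $s=-3/\sqrt{2p}+O(\eta)$ and $D=16+O(\eta)$, so this component is $O(\eta^2)$. For $\kappa=(1,2)$ we have
\[
 s=c(1)+4c(4)=\frac{5}{\sqrt{2p}}\Big(1+\frac{17(p-2)}{20p}\eta+O(\eta^2)\Big),
\]
and so
\[
 \frac{D}{s^2}=\frac{25}{s^2}-2p+5(p-2)\eta=\frac85(p-2)\eta+O(\eta^2).
\]
Consequently
\[
 \Phi_{12}=-\tfrac54\eta\,\phi_3+O(\eta^2),\qquad\phi_3\coloneqq\cos(\theta_1+\theta_2)+ib\sin(\theta_1+\theta_2).
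\]
As $\Phi_{12}=O(\eta)$, its interaction with $\phi_2$ may be computed from $\cQ$ at $\eta=0$, with an error $O(\eta^2)$. The mixed term of $\cQ(\phi_2+\phi_3)$ is then
\[
 q_2^2\Big(2(p-1)\sin\theta_2\sin(\theta_1+\theta_2)-p\cos\theta_2\cos(\theta_1+\theta_2)-ipb\sin(\theta_1+2\theta_2)\Big),
\]
and $\Pi_1$ maps it to $\frac{p-2}{2}q_2^2$. The same computation applies with the two indices interchanged. Thus
\begin{equation}\label{eq:offdiag}
 \ell_{12}=-\tfrac52(p-2)\eta+O(\eta^2),\qquad\ell_{21}=-\tfrac58(p-2)\eta+O(\eta^2).
\end{equation}
For small $\eta$, \eqref{eq:L} follows from \eqref{eq:Lell}, \eqref{eq:diag} and \eqref{eq:offdiag}.
\end{proof}

\section{A frequency transfer theorem}\label{s:transfer}
For $\omega\in\Z^3$, the plane wave
\[
 \Psi_\omega(t,x)\coloneqq\big(e^{-\mu_\omega t+i\omega\cdot x},0\big),\qquad\mu_\omega\coloneqq\sqrt{\frac{|\omega|^2+3}{p-1}},
\]
solves $\cR_3(\Psi_\omega)=0$ on $\R\times\T^3$. Let $\omega_j$ be a point of $\Z^3$ nearest to $j^3\big(\xi_1,\xi_2,\sqrt{\Lambda-|\xi|^2}\big)$. The next theorem connects $\Psi_{\omega_j}$ to the faster decaying wave $\Psi_{\omega_{j+1}}$.

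\begin{theorem}\label{th:transfer}
For every large integer $j$ there exist $T_j\in[cj^{-7/4},Cj^{-7/4}]$ and a smooth map $\psi_j\colon\R\times\T^3\to\C^2\setminus\{0\}$ with the following properties. All constants are positive and independent of $j$.
\begin{enumerate}
\item[(i)] $\psi_j=\Psi_{\omega_j}$ near $\{t\leq0\}$, and $\psi_j$ is a positive multiple of $\Psi_{\omega_{j+1}}$ near $\{t\geq T_j\}$.
\item[(ii)] $\partial_t\log|\psi_j|\leq-cj^3$, and $|\nabla^l\psi_j|\leq C_l\,j^{3l}|\psi_j|$ for all $l$.
\item[(iii)] $|\nabla^l\cR_3(\psi_j)|\leq C_{l,N}\,j^{-N}|\psi_j|$ for all $l$ and $N$.
\end{enumerate}
\end{theorem}
\begin{proof}
Set
\[
 \eps=j^{-1/4},\qquad k=j^3=\eps^{-12},\qquad m=3/k^2,\qquad\delta=e^{-1/\eps}.
\]
We look for $\psi_j(t,x)=\psi(kt,kx)$, so that $\cR_3(\psi_j)=k^2\,\cR_m(\psi)(kt,kx)$. A map of the form \eqref{eq:ansatz} gives a map on $\R\times\T^3$ if $\zeta^\pm\in k^{-1}\Z^3$. Since $\Lambda>|\xi|^2$, every fixed label is within $O(\eps^8)$ of the label of a vector in $k^{-1}\Z^3$. The labels of $\omega_j/k$ and $\omega_{j+1}/k$ are within $O(\eps^2)$ of $(0,0)$ and $(0,6\Lambda)$.

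We will name finitely many labels, independent of $\eps$. Each stands for a nearby vector of $k^{-1}\Z^3$, the first for $\omega_j/k$ and the last for $\omega_{j+1}/k$. The rounding is absorbed by the error terms of \eqref{eq:I} and \eqref{eq:E}.

We use two kinds of solutions of \eqref{eq:ode}, always with $z_1,z_2\geq0$.
\begin{itemize}
\item A \emph{rest} at the label $(Y^-,K^-)$ is a solution with $I\equiv0$ on an interval of length $\eps^{-4}$.
\item An \emph{exchange} from $(Y^-,K^-)$ to $(Y^+,K^+)$ is a solution along which $I$ runs from $\delta$ to $1-\delta$ while the bracket in \eqref{eq:I} stays between two positive constants. Its duration is comparable to $\eps^{-5}$.
\end{itemize}
A \emph{chain} is a finite sequence of rests and exchanges in which each piece begins at the label where the previous one ends. At each junction we require that $E$ is either continuous or has components at most $\delta$ on both sides.

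\textsc{Step 1:} \underline{A chain which raises $K$}. Given $K_0\in\R$ and $\Theta>0$, we claim that for small $\eps$ there is a chain which begins with $K=K_0$, ends with $K\geq K_0+\Theta$, and has $E_r\leq\delta$ at both ends. Its labels and the bound for $E$ do not depend on $\eps$.

Assume first that $p>2$, so $L_{rr}>0$. We write $Y=L\gamma$ with $\gamma\in\R^2$. By \eqref{eq:E} and \eqref{eq:L}, whenever $E_r>0$,
\begin{equation}\label{eq:barrier}
 |E_r-\bar\gamma_r|\geq1,\quad|E-\bar\gamma|_\infty\leq6
 \qquad\Longrightarrow\qquad
 \operatorname{sgn}(\bar\gamma_r-E_r)\,\frac{d}{dt}\log E_r\geq c\,\eps^2 .
\end{equation}
Let $C_0=1+20\sum|L_{rr'}|$.

We begin with a rest at $\gamma=(3,3)$, $K=K_0$, starting from $E=(\delta,\delta)$. By \eqref{eq:barrier}, $E$ remains in $[0,4]^2$, enters $[2,4]^2$ after a time $O(\eps^{-3})$, and stays there.

Next we let $\gamma$ travel once around the boundary of the square $[3,3+J]^2$ in $4J$ unit steps. The integer $J$ and the orientation are chosen below. For a step from $\gamma^-$ to $\gamma^+$ we set
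\begin{equation}\label{eq:Kstep}
 K^+=K^-+\gamma^-\cdot L(\gamma^+-\gamma^-)-C_0
\end{equation}
and solve \eqref{eq:ode} from $I=\delta$ and the current value of $E$. For every $\varrho\in[1,2]$ the condition $|E-\bar\gamma|_\infty\leq\varrho$ is preserved. Indeed, it implies $E_r\geq1$. So when $|E_r-\bar\gamma_r|=\varrho$, \eqref{eq:barrier} moves $E_r$ towards $\bar\gamma_r$ with speed at least $c\eps^2$, whereas $\bar\gamma$ has speed $O(\eps^4)$ by \eqref{eq:I}. At a junction $\bar\gamma$ jumps by at most $2\delta$. Hence $|E-\bar\gamma|_\infty\leq2$ during the whole tour. The bracket in \eqref{eq:I} equals
\[
 C_0+(E-\gamma^-)\cdot L(\gamma^+-\gamma^-)+O(\eps)\in[\tfrac12,2C_0],
\]
so each step is an exchange.

After the tour we pass from $\gamma^-=(3,3)$ to $\gamma^+=(-1,-1)$ with $K^+=K^--C_0$. By \eqref{eq:barrier}, $E$ remains in $[0,5]^2$. The bracket in \eqref{eq:I} again lies in $[\frac12,2C_0]$, so this is an exchange. We finish with a rest at $\gamma=(-1,-1)$, at the end of which $E_r\leq5e^{-c/\eps^2}\leq\delta$.

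By \eqref{eq:Kstep} and Green's formula, the total change of $K$ is
\[
 \oint\gamma\cdot L\,d\gamma+O(J)=\pm(L_{12}-L_{21})J^2+O(J),
\]
where the implied constant depends only on $L$. Since $L_{12}\neq L_{21}$, this exceeds $\Theta$ for one of the two orientations and a large $J$. We fix this $J$ and then take $\eps$ small.

Now let $p<2$. The form of \eqref{eq:I} and \eqref{eq:E} is unchanged if we interchange the signs $\pm$ and substitute
\[
 (t,I,Y,K,L)\mapsto(-t,1-I,-Y,-K,-L).
\]
The new matrix has positive diagonal, so the construction above applies to the transformed system. Read backwards, it gives a chain for the original system with the same total change of $K$. This change does not depend on the starting value of $K$, so we can arrange that the reversed chain begins at $K_0$. The claim is proved.

\textsc{Step 2:} \underline{The end points}. If $E\equiv0$, then \eqref{eq:I} provides an exchange between any two labels with $K^+\leq K^--1$. Take the chain of Step 1 with $K_0=-1$ and $\Theta=6\Lambda+3$. Precede it by an exchange with $E\equiv0$ from the label $(0,0)$. Follow it by two exchanges with $E\equiv0$, first to $(0,6\Lambda+1)$ and then to $(0,6\Lambda)$. The result is a chain from $\omega_j/k$ to $\omega_{j+1}/k$ with $4J+4$ exchanges. Its duration is comparable to $\eps^{-5}$.

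\textsc{Step 3:} \underline{Gluing}. We place the pieces on consecutive intervals starting at $t=2$, and turn each into a map by Lemma~\ref{la:formal}. At first $\psi^-$ is the first coordinate of $\C^2$. After each exchange the two coordinates swap their roles. The number of exchanges is even, so the first coordinate dominates at the end. Before the chain we put $\Psi_{\omega_j}(\cdot/k)$, and after it a positive multiple of $\Psi_{\omega_{j+1}}(\cdot/k)$. In each piece we may add a common constant to $\alpha^\pm$. We choose these constants so that $\alpha$ of the dominant coordinate is continuous at the junctions.

Let $t_*$ be a junction, and continue both adjacent pieces to $[t_*-1,t_*+1]$. On this interval the other coordinate is $O(\eps^\infty)|\psi|$ in both pieces, since $\sqrt\delta=O(\eps^\infty)$. The dominant coordinates have the same wave vector. By Lemma~\ref{la:formal}(b), their data $(\alpha,z)$ solve the same differential equation with the same initial value, up to $O(\eps^\infty)$. By Gronwall's inequality and Lemma~\ref{la:formal}(b) again, the two maps differ by $O(\eps^\infty)|\psi|$. We interpolate between them with a fixed cutoff function of $t-t_*$.

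On every piece $\partial_t\log|\psi|=-\mu+O(\eps)$ and $|\nabla^l\psi|\leq C_l|\psi|$, and the interpolation preserves this. In particular $|\nabla\psi|\geq\frac\mu2|\psi|$. On that region $\cR_m(\psi)$ is a smooth function of the $2$-jet of $\psi$, homogeneous of degree one. Hence the glued map satisfies $\cR_m(\psi)=O(\eps^\infty)|\psi|$. Rescaling gives (i)--(iii), with $T_j$ comparable to $\eps^{-5}/k=j^{-7/4}$.
\end{proof}

\section{Conclusion: Proof of Theorems~\ref{th:main} and~\ref{th:flat}}\label{s:main}
We identify $\C^2$ with the quaternions $\HH$, and $\S^3$ with the unit quaternions. Writing the points of $\HH\setminus\{0\}$ as $e^wv$ with $v\in\S^3$, we consider the target metric
\begin{equation}\label{eq:target}
 H(w)^2\big(dw^2+g_{\S^3}\big),\qquad H(w)=e^w\quad\text{or}\quad H(w)=\frac1{\cosh w}.
\end{equation}
The first choice is Euclidean $\R^4$. The second is the round $\S^4$ in stereographic coordinates. We treat both at once, and put $h=H'/H$, so that $h=1$ or $h=-\tanh w$.

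\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:flat}]
\textsc{Step 1:} \underline{Iteration}. Let $j_0$ be large, $t_{j_0}=2$ and $t_{j+1}=t_j+T_j$. Then $t_j\to t_\infty<\infty$. We set $\psi=\Psi_{\omega_{j_0}}$ for $t\leq2$. On $[t_j,t_{j+1}]$ we let $\psi$ be the positive multiple of $\psi_j(t-t_j,x)$ which makes $\psi$ continuous. By Theorem~\ref{th:transfer}(i), $\psi$ is smooth on $(-\infty,t_\infty)\times\T^3$.

By the $j$-th slab we mean $\{t_j\leq t\leq t_{j+1}\}$ if $j>j_0$, and $\{1\leq t\leq t_{j_0+1}\}$ if $j=j_0$. We call a function \emph{moderate} if it and each of its derivatives is bounded on the $j$-th slab by a constant times a power of $j$. We call it \emph{negligible} if they are all $O(j^{-N})$ for every $N$. The constants must not depend on $j$ or $j_0$. The product of a moderate and a negligible function is negligible. A negligible function is uniformly small when $j_0$ is large, and it extends smoothly by zero to $t\geq t_\infty$.

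Write $\psi=e^w\vartheta$ with $\vartheta\in\S^3$, and set
\[
 \Omega=\vartheta^{-1}\nabla\vartheta,\qquad\rho=|\nabla w|^2+|\Omega|^2+3,\qquad W=H(w)^p\rho^{\frac{p-2}{2}} .
\]
The components $\Omega_0,\dots,\Omega_3$ are imaginary quaternions, and the index $0$ refers to $t$. By Theorem~\ref{th:transfer}(ii), $\nabla w$, $\vartheta$, $\Omega$, $\nabla\log W$ and all real powers of $\rho$ are moderate. Also $w$ is decreasing in $t$, and $w\leq-cj$ on the $j$-th slab. Hence $e^{\sigma w}$ is negligible for every $\sigma>0$.

We claim that
\[
 V\coloneqq W^{-1}\div(W\Omega)\qquad\text{and}\qquad V_0\coloneqq W^{-1}\div(W\nabla w)-h(w)\rho
\]
are negligible. If $H=e^w$, then $\nabla\psi=\psi(\nabla w+\Omega)$ gives $V_0+V=\psi^{-1}\cR_3(\psi)$, and we apply Theorem~\ref{th:transfer}(iii). Passing to $H=1/\cosh w$ multiplies $W$ by $2^p(1+e^{2w})^{-p}$ and changes $h$ by $-2e^{2w}/(1+e^{2w})$. This changes $V$ and $V_0$ by negligible terms. In both cases $V=V_0=0$ for $t\leq2$, because there $\Omega$ is constant, $\Omega_0=0$, $w=-\mu_\omega t$ and $\rho=p\mu_\omega^2$, with $\omega=\omega_{j_0}$.

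\textsc{Step 2:} \underline{Two corrections}. We first find a negligible field $\Xi$ with imaginary components, vanishing for $t\leq1$, such that
\begin{equation}\label{eq:angular}
 \div\big(W(\Omega+\Xi)\big)=0 .
\end{equation}
For $t\geq2$ we take $\Xi_1=\Xi_2=\Xi_3=0$ and
\[
 \Xi_0(t,x)=\frac1{W(t,x)}\int_t^{t_\infty}(WV)(t',x)\,dt' .
\]
This is negligible, because $H(w(t',x))\leq H(w(t,x))$ for $t'\geq t$ and all other factors are moderate or negligible. The function $F=(W\Xi_0)(2,\cdot)$ has mean zero on $\T^3$. Indeed, $WV=\div(W\Omega)$, and $W\Omega_0$ vanishes at $t=2$ and tends to zero as $t\to t_\infty$. Let $\varphi$ be the solution of $\Delta\varphi=F$ on $\T^3$ with mean zero. Let $\chi(t)$ be a fixed cutoff function with $\chi=0$ near $\{t\leq1\}$ and $\chi=1$ near $\{t\geq2\}$. For $t\leq2$ we define
\[
 W\Xi=\big(\chi F,\,-\chi'\,\nabla_x\varphi\big),
\]
which is divergence free. The two definitions fit together smoothly, since $V=0$ near $t=2$. On $1\leq t\leq2$ the weight $W$ is a decreasing function of $t$ alone, so $\Xi$ is negligible there as well.

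Next we define $\tilde\rho$ and $a$ by
\[
 \tilde\rho\coloneqq\rho+\frac{V_0}{h(w)}\eqqcolon|\nabla w|^2+|\Omega+\Xi|^2+3a,
\]
with $\tilde\rho=\rho$ for $t\leq2$. Then $\tilde\rho-\rho$ and $a-1$ are negligible and vanish for $t\leq1$. We fix $j_0$ so large that $a\geq\frac12$ and $\partial_tw\leq-1$. By construction,
\begin{equation}\label{eq:radial}
 \div(W\nabla w)=h(w)\,W\tilde\rho .
\end{equation}

\textsc{Step 3:} \underline{The metric}. Let $g_0$ be the product metric on $\R\times\T^3\times\S^3$. For $t<t_\infty$ we define
\[
 u(t,x,y)\coloneqq y\,\psi(t,x)=e^wv,\qquad v\coloneqq y\,\vartheta(t,x).
\]
For an imaginary quaternion $\nu$ let $Z[\nu]$ be the Killing field $y\mapsto y\nu$ on $\S^3$. Let $g_1$ be the metric, of Kaluza--Klein type, for which the seven fields
\[
 D_l=\partial_l+Z[\vartheta\,\Xi_l\,\vartheta^{-1}]\quad(l=0,\dots,3),\qquad
 \sqrt a\,Z[\mathbf i],\quad\sqrt a\,Z[\mathbf j],\quad\sqrt a\,Z[\mathbf k]
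\]
are orthonormal. These fields are divergence free with respect to $\vol_{g_0}$. The tensor $g_1-g_0$ is negligible, and $d\vol_{g_1}=a^{-3/2}d\vol_{g_0}$. We have $D_lw=\partial_lw$ and $D_lv=v(\Omega_l+\Xi_l)$. So, with respect to the target metric \eqref{eq:target},
\[
 |\nabla u|_{g_1}^2=H(w)^2\tilde\rho .
\]

Consider the quadratic energy $\int|\nabla u'|_{g_1}^2\,d\mathfrak m$ of maps $u'$ into the target, with the fixed measure $d\mathfrak m=WH(w)^{-2}d\vol_{g_0}$. Its Euler--Lagrange equations at $u$ are
\[
 \sum_lD_l(WD_lw)=h(w)W\tilde\rho,\qquad
 \sum_lD_l(WD_lv)+aW\Delta_{\S^3}v\in\R v .
\]
The first is \eqref{eq:radial}. The left-hand side of the second equals
\[
 v\Big(\div\big(W(\Omega+\Xi)\big)-W|\Omega+\Xi|^2-3aW\Big),
\]
which is a real multiple of $v$ by \eqref{eq:angular}. Thus $u$ is critical for this energy.

The map $u$ is a submersion, since $\partial_tw\leq-1$ and $y\mapsto y\vartheta$ is an isometry. We define $g$ by multiplying $g_1$ on the three-dimensional kernel of $du$ by the factor
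\[
 a\,(\rho/\tilde\rho)^{\frac{p-2}{3}},
\]
leaving its orthogonal complement, and $g_1$ on that complement, unchanged. The gradients of the components of $u$ lie in the complement, so they are the same for $g$ and $g_1$. Moreover $d\vol_g=(\rho/\tilde\rho)^{(p-2)/2}d\vol_{g_0}$, and therefore
\[
 |\nabla u|_g^{p-2}\,d\vol_g=H(w)^{p-2}\rho^{\frac{p-2}{2}}\,d\vol_{g_0}=d\mathfrak m .
\]
Hence the first variation of $\mathcal{E}_p$ at $u$ is $\frac p2$ times that of the quadratic energy. So $u$ is $p$-harmonic with respect to $g$ on $\{t<t_\infty\}$.

In the standard orthonormal frames, the differential of $(w,v)$ has moderate entries and a $4\times4$ minor of modulus $|\partial_tw|\geq1$. The $g_1$-orthogonal projection onto its kernel is therefore moderate. It follows that $g-g_0$ is negligible. So are $u$, $|\nabla u|_g^{p-2}\nabla u$ and $|\nabla u|_g^p$, each being a positive power of $e^w$ times a moderate factor. We set
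\[
 g=g_0,\qquad u=0\qquad\text{for }t\geq t_\infty .
\]
Then $g$ and $u$ are smooth on $\R\times\T^3\times\S^3$, equation \eqref{eq:pharm} holds everywhere, and the zero set of $u$ is $\{t\geq t_\infty\}$. If $n>7$, we take the product with the flat torus $\T^{n-7}$ and let $u$ be independent of the new variables. The domain is now $\R\times\Sigma$ with $\Sigma=\T^{n-4}\times\S^3$.

\textsc{Step 4:} \underline{The Euclidean target}. Let $H=e^w$. Near a point of $\{t=t_\infty\}$ we use the coordinate $t-t_\infty$ together with normal coordinates on $\Sigma$. At the origin $g$ is the Euclidean inner product. So the metrics with coefficients $g_{ll'}(\sigma\,\cdot)$ converge to the Euclidean metric in $C^\infty(\overline{B^n})$ as $\sigma\to0^+$. The map $u(\sigma\,\cdot)$ is $p$-harmonic for the rescaled metric and vanishes exactly on a half-ball. This proves Theorem~\ref{th:flat}.

\textsc{Step 5:} \underline{The spherical target}. Let $H=1/\cosh w$, so that $u$ takes values in $\S^4=\HH\cup\{\infty\}$. The inversion $\iota(\nu)=\nu/|\nu|^2$ is an isometry of $\S^4$. For $|t|\leq1$ we have $g=g_0$ and $u(-t,\cdot)=\iota\circ u(t,\cdot)$. We may therefore redefine $u$ for $t\leq0$ by this formula, and $g$ by even reflection. The result is a smooth $p$-harmonic map on $\R\times\Sigma$ which equals $0$ for $t\geq t_\infty$ and $\infty$ for $t\leq-t_\infty$. It is surjective, since $|u|$ takes every value and $y$ ranges over $\S^3$.

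The manifold $\Sigma$ embeds in $\R^n$ as a hypersurface. To see this, start from $\S^3\subset\R^4$ and add one circle factor at a time, by rotating a half-space containing the hypersurface about its boundary. We place $\Sigma$ in a coordinate ball of $\S^n$, or of any given $n$-manifold, and identify a tubular neighborhood with $(-t_\infty-2,t_\infty+2)\times\Sigma$. By the Jordan--Brouwer theorem, $\Sigma$ separates the ball. We extend $u$ by the constant $0$ on one side and by the constant $\infty$ on the other. In the region $|t|>t_\infty+1$, where $u$ is locally constant, we interpolate between $g$ and the ambient metric. This proves Theorem~\ref{th:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alessandrini}
G.~Alessandrini.
Critical points of solutions to the $p$-Laplace equation in dimension two.
\emph{Boll. Un. Mat. Ital. A (7)}, 1:239--246, 1987.

\bibitem{Aronszajn}
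N.~Aronszajn.
A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order.
\emph{J. Math. Pures Appl. (9)}, 36:235--249, 1957.

\bibitem{BI}
B.~Bojarski and T.~Iwaniec.
$p$-harmonic equation and quasiregular mappings.
\emph{Banach Center Publ.}, 19:25--38, 1987.

\bibitem{CH}
M.~C. Cross and P.~C. Hohenberg.
Pattern formation outside of equilibrium.
\emph{Rev. Mod. Phys.}, 65:851--1112, 1993.

\bibitem{GL}
N.~Garofalo and F.-H. Lin.
Monotonicity properties of variational integrals, $A_p$ weights and unique continuation.
\emph{Indiana Univ. Math. J.}, 35:245--268, 1986.

\bibitem{GM}
S.~Granlund and N.~Marola.
On the problem of unique continuation for the $p$-Laplace equation.
\emph{Nonlinear Anal.}, 101:89--97, 2014.

\bibitem{Iliashenko}
A.~Iliashenko.
Discreteness of critical points and fibres and two-map unique continuation for conformal $\phi$-curves and weakly-conformal $k$-harmonic maps.
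arXiv:2611.36533, 2026.

\bibitem{Manfredi}
J.~J. Manfredi.
$p$-harmonic functions in the plane.
\emph{Proc. Amer. Math. Soc.}, 103:473--479, 1988.

\bibitem{MMS}
D.~Martino, K.~Mazowiecka, and A.~Schikorra.
Existence of nontrival $n$-harmonic maps via min-max methods.
arXiv:2601.05700, 2026.

\bibitem{Martio}
O.~Martio.
Counterexamples for unique continuation.
\emph{Manuscripta Math.}, 60:21--47, 1988.

\bibitem{Miller}
K.~Miller.
Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients.
\emph{Arch. Rational Mech. Anal.}, 54:105--117, 1974.

\bibitem{Plis}
A.~Pli\'s.
On non-uniqueness in Cauchy problem for an elliptic second order differential equation.
\emph{Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys.}, 11:95--100, 1963.

\bibitem{SU}
J.~Sacks and K.~Uhlenbeck.
The existence of minimal immersions of $2$-spheres.
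\emph{Ann. of Math. (2)}, 113:1--24, 1981.

\bibitem{Sampson}
J.~H. Sampson.
Some properties and applications of harmonic mappings.
\emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 11:211--228, 1978.

\end{thebibliography}
\end{document}
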